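# The quantum McKay correspondence in all ADE types and Ruan's conjecture for transversal ADE singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ruan's cohomological crepant resolution conjecture for every projective variety with transversal ADE singularities and arbitrary monodromy. We extend it to all genera and any number of marked points. The main step identifies the equivariant Gromov–Witten classes of $[\mathbb C^2/G]$ with those of its minimal resolution, for every finite $G\subset SL_2(\mathbb C)$. This settles the Bryan–Gholampour conjecture in types $E_6,E_7,E_8$. The same computation proves their conjecture for $[\mathbb C^3/\bar G]$, for every finite $\bar G\subset SO(3)$.

## 1. Introduction

### 1.1 Notation

Let $V=\mathbb C^2$, let $G\subset SL(V)$ be finite and nontrivial, and let $Y\to V/G$ be the minimal resolution. Let $\chi_0=1,\chi_1,\dots,\chi_\ell$ be the irreducible characters, and put $d_j=\chi_j(1)$. The McKay correspondence labels the exceptional curves $E_1,\dots,E_\ell$, compatibly with the normalizer of $G$ in $GL(V)$. We identify a curve class $\beta=\sum b_jE_j$ with the character $\sum b_j\chi_j$. Sums over $\beta>0$ run over the positive roots.

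If $G$ is cyclic we take it diagonal, acting on the first axis by $\chi_1$. Then $\chi_j=\chi_1^j$, and $E_1$ meets the strict transform of that axis.

Let $T\subset GL(V)$ be the diagonal torus if $G$ is cyclic, and the scalar torus otherwise. Its weights are $t_1,t_2$, with $t_1=t_2=t$ in the scalar case.

Write the eigenvalues of $h\in G$ as $e^{\pm2\pi ia(h)}$ with $0\le a(h)\le\frac12$. On the space $H$ of class functions put
$$(f,f')=\frac1{|G|}\sum_hf(h)f'(h^{-1}),\qquad \phi_f=2\sin(\pi a)\,f=\sqrt{2-\chi_V}\;f,\qquad \phi_j=\phi_{\chi_j}.$$
The indicator function $e_h$ of the conjugacy class of $h$ is identified with the fundamental class of the corresponding sector of $[V/G]$. Following [BGr, BG1], define
$$M(1)=e_1,\qquad M(E_j)=i\phi_j,\qquad q_j^\circ=\exp(2\pi i\,d_j/|G|).$$

For $2g-2+n>0$, let $\Omega_{g,n}(\gamma_1,\dots,\gamma_n)\in H^*(\overline M_{g,n})$ denote the Gromov–Witten class. For $Y$ and $[V/G]$ these classes are $T$-equivariant. For $Y$ we sum over curve classes with weight $q^\beta=\prod q_j^{b_j}$.

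### 1.2 Results

**Theorem A.** For every $G$ and all $g,n$, the series $\Omega^Y_{g,n}(\gamma_1,\dots,\gamma_n)$ is a rational function of $q$, regular at $q^\circ$. Its value there is $\Omega^{[V/G]}_{g,n}(M\gamma_1,\dots,M\gamma_n)$.

By the divisor equation, the Taylor expansion of $\Omega^Y$ at $q^\circ$ therefore gives all primary and ancestor invariants of $[V/G]$. For the scalar torus and twisted classes $u,v,w,x$, formula (2) below gives the genus-zero potential:
$$\partial_u\partial_v\partial_wF_0^{[V/G]}(x)=t\sum_{\beta>0}(u,\phi_\beta)(v,\phi_\beta)(w,\phi_\beta)\cot\Big(\frac{\pi\beta(1)}{|G|}+\frac{(x,\phi_\beta)}2\Big).\tag{1}$$
This is [BG1, Conjecture 11].

Now let $X$ be a projective variety with *transversal ADE singularities*. This means that its singular locus $S$ is smooth, and that along $S$ the variety is locally analytically $\mathbb C^k\times V/G$. The group may depend on the component of $S$. Let $\mathcal X$ be the associated orbifold, and let $\rho:Z\to X$ be the crepant resolution, locally $\mathbb C^k\times Y$.

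Let $\hat S\to S$ be the finite étale cover parametrizing the components of the fibres of $\rho$. Let $\check S\to S$ be the one parametrizing the nontrivial conjugacy classes of the local groups. Pull-back and Gysin maps give
$$H^*(Z)=H^*(X)\oplus H^{*-2}(\hat S),\qquad H^*_{CR}(\mathcal X)=H^*(X)\oplus H^{*-2}(\check S).$$
The second summands are the cohomologies of two local systems on $S$, which $M$ identifies. Extending by the identity on $H^*(X)$ gives a graded isomorphism $M:H^*(Z)\to H^*_{CR}(\mathcal X)$.

Take one variable $q_j$ for each monodromy orbit of exceptional curves. Let $\Omega^{Z/X}$ be the sum, with weights $q^\beta$, of the Gromov–Witten classes of $Z$ over all $\beta$ with $\rho_*\beta=0$.

**Theorem B.** For every such $X$ and all $g,n$, the series $\Omega^{Z/X}_{g,n}(\gamma_1,\dots,\gamma_n)$ is rational in $q$ and regular at $q^\circ$. Its value there is the degree-zero Gromov–Witten class of $\mathcal X$ with insertions $M\gamma_1,\dots,M\gamma_n$. In particular, $M$ is an isometry and a ring isomorphism from the quantum corrected cohomology ring $H^*_\rho(Z)(q^\circ)$ to $H^*_{CR}(\mathcal X)$.

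Finally, let $\bar G\subset SO(3)$ be finite, with preimage $G\subset SU(2)$. For a root $\beta$, let $\beta_+$ be the sum of its constituents that are trivial on $-1$. This is a character of $\bar G$. For a class function $x$ on $\bar G$, put $l_\beta(x)=(x,\sqrt{3-\operatorname{tr}}\;\beta_+)$.

**Theorem C.** For twisted classes $u,v,w,x$, the genus-zero potential of $[\mathbb C^3/\bar G]$, equivariant for the scalar torus, satisfies
$$\partial_u\partial_v\partial_wF_0(x)=\frac14\sum_{\beta>0,\ \beta_+\ne0}l_\beta(u)l_\beta(v)l_\beta(w)\cot\Big(\frac{\pi\beta_+(1)}{|\bar G|}+\frac{l_\beta(x)}2\Big).$$

This is [BG3, Conjecture 4]. By [BG3, Proposition 5], it implies the genus-zero crepant resolution conjecture for all polyhedral singularities.

### 1.3 Previous work

Ruan's conjecture was stated in [Ru]. Perroni [P1, P2] proved the ring isomorphism of Theorem B for transversal $A_1$ singularities, and for transversal $A_2$ singularities with trivial monodromy under further hypotheses. He conjectured it for $A_n$ with trivial monodromy. The best later results known to me are these.

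- **Type A.** Coates, Corti, Iritani and Tseng [CCIT] proved the equivariant genus-zero correspondence, which gives Perroni's $A_n$ conjecture. Higher genus is treated in [Zh, BCR, Hu2].
- **Type D.** Hu [Hu1] proved (1). Brini and Ma [BM] proved the integral and all-genus descendent correspondences for the surface.
- **Type E.** Li and Perroni [LP] proved the case $(g,n)=(0,3)$ of Theorem A, by exact matrix computations.
- **Subgroups of $SO(3)$.** Theorem C was known for cyclic, dihedral and tetrahedral groups [BG2, BG3, Hu1].

To my knowledge, the following results are new:

- Theorem A in types $E_6,E_7,E_8$ beyond three-point functions, already in genus zero.
- Theorem B for all ADE types, arbitrary monodromy and all genera.
- Theorem C for the octahedral and icosahedral groups.

We do not treat integral structures, or curve classes of $Z$ not contracted by $\rho$.

As in [BCR, PT, BM], we compare Givental $R$-matrices. The new idea is to restrict the quantum differential equation of $Y$ to the line through $q^\circ$ in the direction of $-1\in G$. On this line the equation splits into Gauss hypergeometric equations. At its two ends, the line meets the walls of the even and of the odd affine simple roots, and these walls supply an initial condition for every column of $R$. The argument is uniform in $G\ni-1$.

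We fix the remaining scalar using the vanishing of virtual classes on a symplectic surface. This is close in spirit to Hu's reduction [Hu2], but does not need the vanishing conjecture made there.

## 2. Results used

In the proof of Theorem A we give $t_1,t_2$ nonzero numerical values, with $t=1$ for the scalar torus. This loses nothing. For insertions among $1,E_j$, each cohomological component of $t_1t_2\Omega_{g,n}$ is a homogeneous polynomial in the $t_i$. Its degree is the same for every curve class and for the orbifold, so its coefficients can be recovered by interpolation.

We identify $H_T^*(Y)$ with $H$ through $M$. The unit is $e_1$, and the span $\mathfrak h$ of the $E_j$ consists of the functions vanishing at $1$. McKay's formula $E_j\cdot E_k=-(\phi_j,\phi_k)$ shows that, for $t=1$, both Poincaré pairings become $(\ ,\ )$. For general weights the only change is $(e_1,e_1)=1/(|G|t_1t_2)$.

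### 2.1 The quantum product

Let $Q=(\mathbb C^*)^\ell$, with coordinates $q_j$. A vector $v\in\mathfrak h$ defines a vector field on $Q$ by
$$\partial_vq^\beta=(v\cdot\beta)q^\beta=i(v,\phi_\beta)q^\beta.$$
The *wall* of a root $\beta$ is the irreducible divisor $q^\beta=1$. For the scalar torus and $u,v,w\in\mathfrak h$, [BG1, Theorem 1] gives
$$(u\star v,w)=\sum_{\beta>0}(u\cdot\beta)(v\cdot\beta)(w\cdot\beta)\frac{1+q^\beta}{1-q^\beta}=\sum_{\beta>0}(u,\phi_\beta)(v,\phi_\beta)(w,\phi_\beta)\cot\frac{\log q^\beta}{2i}.\tag{2}$$
This product is equivariant for the Weyl group $W$, which acts on $Q$ and $\mathfrak h$ and fixes $e_1$.

For cyclic $G$ and the diagonal torus, $\star$ is again rational with poles only on walls [Ma]. Its Taylor expansion at $q^\circ$ is the big quantum product of $[V/G]$, by [CCIT, Appendix A]. Our change of variables is the complex conjugate of the one used there.

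### 2.2 The Givental–Teleman theorem

We use the conventions of [PPZ]. Call $R\in1+z\operatorname{End}(H)[[z]]$ *symplectic* if $R(z)R^*(-z)=1$. Such series act on the left on cohomological field theories with unit.

Teleman's theorem [Te] says that a semisimple theory, over an algebraically closed field of characteristic zero, equals $R.\omega$ for a unique symplectic $R$. Here $\omega$ is its degree-zero part, which is determined by the Frobenius algebra.

Shift the theory by a formal class $x$. Let $\psi_j$ be the idempotents of $\star_x$, rescaled so that $(\psi_j,\psi_j)=1$, and write $v\star\psi_j=\theta_j(v)\psi_j$. Then $s=R\psi_j$ and $\theta=\theta_j$ satisfy [Gi, Te]
$$z\,ds+\theta s=\Theta s,\qquad\text{where }\Theta(v)=v\star.\tag{3}$$

For $Y$, the divisor equation identifies the shift by $x\in\mathfrak h$ with the substitution $q^\beta\mapsto e^{x\cdot\beta}q^\beta$. So (3) is a differential equation on $Q$. The form $\Theta$ is self-adjoint and satisfies $d\Theta=\Theta\wedge\Theta=0$. The $\theta_j$ remain distinct on $\mathfrak h$, since they all take the value $1$ on $e_1$.

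### 2.3 Orbifold Riemann–Roch

Let $\Gamma\subset SL_d$ be finite, and let the scalar torus act with weight $t$. Identify the fundamental class of the sector of $h$ with $t^{\operatorname{age}(h)}e_h$. Tseng's Grothendieck–Riemann–Roch formula [Ts] says that the theory of $[\mathbb C^d/\Gamma]$ is $R.\omega$, where:

- $\omega$ is given by the convolution algebra of class functions, with pairing $t^{-d}(\ ,\ )$. Its idempotents are multiples of the irreducible characters.
- If $h$ has eigenvalues $e^{2\pi ia_k}$ with $0\le a_k<1$, then $R$ multiplies $e_h$ by
$$\exp\sum_{m\ge1}\sum_k\frac{(-1)^mB_{m+1}(a_k)}{m(m+1)}\Big(\frac zt\Big)^m.$$

Put
$$\Delta_a(z)=\exp\Big(-\sum_{k\ge1}\frac{B_{2k}(a)}{k(2k-1)}z^{2k-1}\Big).$$
For $[V/G]$ with $t=1$, the matrix $R$ is pointwise multiplication by $\Delta_a(z)$. For $[\mathbb C^3/\bar G]$ with $t=2$, it is a scalar series times $\Delta_{2a}(z/2)$. Stirling's formula gives, as $z\to0^+$,
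$$\frac{\Gamma(z^{-1}+b)\,\Gamma(z^{-1}+1-b)}{\Gamma(z^{-1}+a)\,\Gamma(z^{-1}+1-a)}\sim\frac{\Delta_a(z)}{\Delta_b(z)}.\tag{4}$$

## 3. Formal solutions near the walls

A *solution* of (3) is a series $s=\sum_{m\ge0}s_mz^m$, together with a one-form $\theta$ independent of $z$. Thus $s_0$ is a common eigenvector of the operators $v\star$, and
$$ds_m=(\Theta-\theta)s_{m+1}.\tag{5}$$
Pairing the case $m=0$ with $s_0$ shows that $(s_0,s_0)$ is constant.

**Lemma 1.** On a connected open set of semisimple points, let $s$ be a solution with $s_0=\psi_j$. Every solution with the same $\theta$ and meromorphic coefficients lies in $\mathbb C[[z]]\,s$. The same holds in the formal neighbourhood of a semisimple point.

*Proof.* The lowest nonzero coefficient of such a solution is $f\psi_j$ for some function $f$. Pairing (5) with $\psi_j$ gives $df=0$. Subtract the corresponding multiple of $s$ and repeat. ∎

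For the rest of this section the torus is scalar. Away from the walls, the same arguments apply to the diagonal torus.

By (2), $\Theta$ has logarithmic poles on the walls. The residue on the wall of $\beta$ is
$$N_\beta=2(\,\cdot\,,\phi_\beta)\phi_\beta,$$
which is four times the orthogonal projection onto $\mathbb C\phi_\beta$.

Call $p\in Q$ *good* if the positive roots whose walls contain $p$ are mutually orthogonal. Near a good point, choose coordinates $\eta_1,\dots,\eta_\ell$ in which these walls are $\eta_1=0,\dots,\eta_k=0$. We allow $k=0$. By a *logarithmic field* we mean a constant linear combination of the fields $\eta_j\partial_{\eta_j}$ for $j\le k$ and $\partial_{\eta_j}$ for $j>k$.

**Lemma 2.** Let $p$ be good and let $\zeta$ be a logarithmic field. Let $\psi$ be an eigenvector of $\Theta(\zeta)|_p$ with a simple eigenvalue. Then near $p$ there is a solution with holomorphic coefficients $s_m$, with $\theta$ logarithmic, and with $s_0(p)=\psi$. On each wall through $p$ we have $N_\beta s=\operatorname{res}_\beta(\theta)\,s$, and this residue is the constant $0$ or $4$.

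*Proof.* Near $p$, split the trivial bundle as $L\oplus L'$. Here $L$ is the eigenline of $\Theta(\zeta)$ through $\psi$, with eigenvalue $\mu_0$, and $L'$ is the invariant complement. Choose a generator $\tilde s_0$ of $L$ with $\tilde s_0(p)=\psi$, and put $\nabla_\zeta=z\zeta-\Theta(\zeta)$.

We first solve $\nabla_\zeta\tilde s=-\mu\tilde s$, where $\mu=\sum\mu_mz^m$ and $\tilde s_m\in L'$ for $m\geq1$. The equation of order $m$ is
$$(\Theta(\zeta)-\mu_0)\tilde s_m-\mu_m\tilde s_0=\zeta\tilde s_{m-1}+\sum_{0<j<m}\mu_j\tilde s_{m-j}.$$
It has a unique holomorphic solution, because $\Theta(\zeta)-\mu_0$ is invertible on $L'$.

Let $\zeta'$ be another logarithmic field. Write $\nabla_{\zeta'}\tilde s\equiv e$ modulo $\mathcal O[[z]]\tilde s$, with $e\in L'[[z]]$. Since $\nabla_\zeta$ and $\nabla_{\zeta'}$ commute, $\nabla_\zeta e\equiv-\mu e$. The lowest coefficient of $e$ is therefore killed by $\Theta(\zeta)-\mu_0$, so $e=0$.

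Hence $z\,d\tilde s+\tilde\theta\tilde s=\Theta\tilde s$ for a series $\tilde\theta=\sum\tilde\theta_mz^m$ of logarithmic forms. These forms are closed, by flatness. Taking residues on a wall gives $\operatorname{res}_\beta(\tilde\theta)\tilde s=N_\beta\tilde s$. Since $N_\beta(N_\beta-4)=0$, the residue is $0$ or $4$.

So for $m\ge1$ the form $\tilde\theta_m$ is holomorphic, say $\tilde\theta_m=df_m$ with $f_m(p)=0$. Take $\theta=\tilde\theta_0$ and $s=\exp(\sum_{m\ge1}f_mz^{m-1})\tilde s$. ∎

Suppose the wall of $\beta$ is $\eta_1=0$. Apply the lemma with $\zeta=\eta_1\partial_{\eta_1}$ and $\psi=\phi_\beta/\sqrt2$. On the wall, $s=f\psi$ for a scalar series $f$.

Restrict (3) to the wall, along logarithmic fields. Its constant term in $z$ gives $\Theta\psi=\theta\psi$ there, and the full equation then gives $df=0$. After dividing by $f$ we obtain the *wall solution* $s^\beta$, normalized by
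$$s^\beta=\phi_\beta/\sqrt2\quad\text{on the wall of }\beta.\tag{6}$$

## 4. A segment through the orbifold point

In this section $-1\in G$ and the torus is scalar. Every noncyclic $G$ contains $-1$.

Define $(Jf)(h)=f(-h)$. Then $J\chi_j=\epsilon_j\chi_j$, where $\epsilon_j=\pm1$ is the *parity* of $j$. Since $\chi_V$ is odd, adjacent vertices of the McKay graph have opposite parities.

Put $\nu=1-4a$. We regard functions of $a$ as pointwise multiplication operators on $H$. These operators and $J$ are self-adjoint, and $J\nu=-\nu J$.

Let $\delta$ be the regular character, so that $\phi_\delta=0$. The real roots of the affine root system are the virtual characters $\pm\beta+k\delta$ with $\beta>0$ and $k\in\mathbb Z$. The simple roots are $\chi_0,\dots,\chi_\ell$.

For $-1\le y\le1$, define
$$\tau(\alpha)=\frac{\alpha(1)+y\,\alpha(-1)}{|G|},\qquad q(y)^\beta=e^{2\pi i\tau(\beta)},\qquad\xi=\frac{\pi y}2.$$
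Then $q(0)=q^\circ$, and the tangent vector $d/d\xi$ is $2e_{-1}\in\mathfrak h$.

We have $\tau(\delta)=1$ and $\tau(\chi_j)=d_j(1+\epsilon_jy)/|G|$. So the open segment meets no wall. At $y=-\epsilon$, the positive real roots with $\tau=0$ are those supported on vertices of parity $\epsilon$. These are exactly the simple roots of that parity, and they are mutually orthogonal. Both endpoints are therefore good.

Let $s^j$ be the wall solution near $q(-\epsilon_j)$ that equals $\phi_j/\sqrt2$ on its wall. For $j=0$ this is minus the wall solution of the highest root.

### 4.1 Multiplication by $e_{-1}$

The next lemma is a form of the classification of roots by defect [DR]; compare [Ko]. Let $U_m$ be the character of $\operatorname{Sym}^mV$, with $U_{-1}=0$ and $U_{-2}=-1$.

**Lemma 3.** The positive real roots $\alpha$ with $\alpha(-1)\ne0$ are exactly
$$\alpha_{j,m}=\chi_j\,(U_m+U_{m-1}),\qquad0\le j\le\ell,\quad m\ge0,$$
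and these are distinct.

*Proof.* Let $\sigma_\epsilon$ be the product of the commuting simple reflections of parity $\epsilon$. Write $f=f_++f_-$ by parity. Then $\sigma_\epsilon$ fixes $f_{-\epsilon}$ and replaces $f_\epsilon$ by $\chi_Vf_{-\epsilon}-f_\epsilon$.

Since $\chi_VU_m=U_{m+1}+U_{m-1}$, one of $\sigma_\pm$ sends $\alpha_{j,m}$ to $\alpha_{j,m+1}$, and the other sends it to $\alpha_{j,m-1}$. So the $\alpha_{j,m}$ are real roots. Their values
$$\alpha_{j,m}(1)=(2m+1)d_j,\qquad\alpha_{j,m}(-1)=(-1)^m\epsilon_jd_j$$
determine $m$ and $\epsilon_j$. These determine the word in $\sigma_\pm$ that carries $\chi_j$ to $\alpha_{j,m}$, and hence determine $j$.

Conversely, let $\alpha$ be a positive real root, and suppose $\alpha(-1)$ is nonzero with sign $\epsilon$. Then
$$(\sigma_\epsilon\alpha)(1)=\alpha(1)-2|\alpha(-1)|,\qquad(\sigma_\epsilon\alpha)(-1)=-\alpha(-1).$$
The root $\sigma_\epsilon\alpha$ is positive unless $\alpha$ is simple. Induction on $\alpha(1)$ finishes the proof. ∎

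**Proposition 4.** At $q(y)$ with $|y|<1$, quantum multiplication by $e_{-1}$ is
$$C=-\tan\xi+\sec\xi\,\big(\sin(\nu\xi)+\cos(\nu\xi)J\big).$$

*Proof.* Both operators are self-adjoint and send $e_1$ to $e_{-1}$. So it suffices to compare their matrix elements on $f,f'\in\mathfrak h$.

Insert the expansion $\pi\cot\pi\tau=\lim_{K\to\infty}\sum_{|k|\le K}(\tau+k)^{-1}$ in (2). Each resulting term is unchanged when its affine root is negated. Hence
$$(e_{-1}\star f,f')=\frac1\pi\sum_\alpha\frac{(e_{-1},\phi_\alpha)(f,\phi_\alpha)(f',\phi_\alpha)}{\tau(\alpha)},$$
where $\alpha$ runs over the positive real roots in order of increasing $\alpha(1)$. This order is legitimate: its partial sums differ from the symmetric ones by a bounded number of terms, which tend to zero.

Since $(e_{-1},\phi_\alpha)=2\alpha(-1)/|G|$, only the roots of Lemma 3 contribute. For $\alpha=\alpha_{j,m}$ put $l=(-1)^m(2m+1)$, which runs through $1+4\mathbb Z$. Then
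$$\phi_\alpha=\pm2\sin(\pi la)\chi_j,\qquad\frac{(e_{-1},\phi_\alpha)}{\tau(\alpha)}=\frac{2\epsilon_j}{l+\epsilon_jy}.$$
For each $j$, the sum over $l$ in order of increasing $|l|$ converges, because the numerator is periodic in $l$. The projection onto the span of the $\chi_j$ of parity $\epsilon$ is $(1+\epsilon J)/2$. Therefore $(e_{-1}\star f,f')=(C'f,f')$, where
$$C'=\frac4\pi\sum_l\sum_{\epsilon=\pm1}\frac{\sin(\pi la)\,(\epsilon+J)\sin(\pi la)}{l+\epsilon y}=\frac4\pi\sum_l\frac{y\big(\sin\frac{\pi l\nu}2-1\big)+l\cos\frac{\pi l\nu}2\,J}{l^2-y^2}.$$
Here we used $J\sin(\pi la)=\cos(\pi la)J$ and $l\equiv1\pmod4$.

Now apply the classical Fourier expansions in $\nu$:
$$\frac{\sin\nu\xi}{\cos\xi}=\frac4\pi\sum_l\frac{y\sin\frac{\pi l\nu}2}{l^2-y^2}\quad(|\nu|\le1),\qquad\frac{\cos\nu\xi}{\cos\xi}=\frac4\pi\sum_l\frac{l\cos\frac{\pi l\nu}2}{l^2-y^2}\quad(|\nu|<1).$$
At $\nu=1$ the first is the expansion of $\tan\xi$. The values $\nu=\pm1$ occur only at $h=\pm1$. There the $J$-term contributes nothing, because $f(1)=f'(1)=0$. Thus $(C'f,f')=(Cf,f')$. ∎

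The operator $\nu J$ is skew-adjoint, anticommutes with $J$, and has square $-\nu^2$. So
$$O(\xi)=\exp(\xi\nu J/2)=\cos\frac{\nu\xi}2+\sin\frac{\nu\xi}2\,J$$
is orthogonal, and
$$C=O\,(-\tan\xi+\sec\xi\,J)\,O^{-1}.\tag{7}$$
At the endpoints,
$$O(-\epsilon_j\pi/2)\chi_j=\phi_j/\sqrt2,\qquad O(\epsilon_j\pi/2)\chi_j=\sqrt2\cos(\pi a)\chi_j.\tag{8}$$

### 4.2 The wall solutions on the segment

Fix $j$ and write $\epsilon=\epsilon_j$. Put $r=(1+\epsilon\sin\xi)/2$ and $c=2/z+1/2$. With $F={}_2F_1$, define
$$A=F\Big(\frac\nu2,-\frac\nu2;c;r\Big),\qquad B=-\frac{\cos\xi}{4c}\,F\Big(1+\frac\nu2,1-\frac\nu2;c+1;r\Big).$$
Since $1/(c)_m=O(z^m)$, these are formal series in $z$. Their coefficients are polynomials in $\nu^2$, $\sin\xi$ and $\cos\xi$.

**Proposition 5.** On the segment near $y=-\epsilon$, we have $s^j=O\,(A+\nu B)\chi_j$. The quantum product is semisimple on the whole open segment, with normalized idempotents $O(\xi)\chi_0,\dots,O(\xi)\chi_\ell$.

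*Proof.* The form $\theta$ of $s^j$ restricts to an eigenvalue of $2C\,d\xi$ with a pole at $y=-\epsilon$. By (7), it equals $2(\epsilon\sec\xi-\tan\xi)\,d\xi$. So $k=O^{-1}s^j$ satisfies
$$k'+\tfrac12\nu Jk=\frac2z\sec\xi\,(J-\epsilon)k.\tag{9}$$
By (6) and (8), $k=\chi_j$ at the endpoint.

A solution of (9) with holomorphic coefficients is determined by its value at the endpoint. Indeed, let $k_m$ be the lowest nonzero coefficient of a difference of two such solutions. Then $k_m$ has parity $\epsilon$. Since $\nu J$ reverses parity, the parity-$\epsilon$ part of the next equation is $k_m'=0$. So $k_m$ cannot vanish at the endpoint.

The series $(A+\nu B)\chi_j$ has the required value at the endpoint. It satisfies (9) provided that
$$A'=\frac\epsilon2\nu^2B,\qquad B'=-\frac\epsilon2A-\frac{4\epsilon}z\sec\xi\,B.$$
We check these with $\nu$ an indeterminate, using $r'=\frac\epsilon2\cos\xi$ and $\cos^2\xi=4r(1-r)$. The first is the differentiation formula for $F$. The second, multiplied by $\nu^2$, becomes the hypergeometric equation
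$$r(1-r)A_{rr}+(c-r)A_r+\frac{\nu^2}4A=0.$$
This proves the formula for $s^j$.

In particular, $s^j_0=O\chi_j$ is a common eigenvector of all operators $v\star$ near the endpoint. By analyticity it remains one on the whole open segment. As $j$ varies, these vectors form an orthonormal basis of $H$. ∎

For $0\le r\le1$, our formal series are the asymptotic expansions of the actual hypergeometric functions as $z\to0^+$. This holds because the terms of index at least $m$ sum to $O(c^{-m})$. So we can evaluate them by classical summation formulas.

At $\xi=0$ we have $r=\frac12$. A contiguity relation and Bailey's sum [DLMF, 15.4.30] give
$$A+\nu B=F\Big(1+\frac\nu2,-\frac\nu2;c;\frac12\Big)=\frac{\Gamma(z^{-1}+\frac14)\,\Gamma(z^{-1}+\frac34)}{\Gamma(z^{-1}+a)\,\Gamma(z^{-1}+1-a)}.$$
At the opposite endpoint we have $r=1$ and $B=0$. Gauss's sum [DLMF, 15.4.20] gives
$$A=\frac{\Gamma(2z^{-1}+\frac12)^2}{\Gamma(2z^{-1}+2a)\,\Gamma(2z^{-1}+1-2a)}.$$
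By (4), we obtain two identities of formal series:
$$(A+\nu B)\big|_{y=0}=\frac{\Delta_a(z)}{\Delta_{1/4}(z)},\qquad(A+\nu B)\big|_{y=\epsilon}=\frac{\Delta_{2a}(z/2)}{\Delta_{1/2}(z/2)}.\tag{10}$$

## 5. Proof of Theorem A

Write $[\ \cdot\ ]_m$ for the component in $H^{2m}(\overline M_{g,n})$. Let $\mathbb E$ be the Hodge bundle, with Chern classes $\lambda_k$.

### 5.1 A normalization condition

**Lemma 6.** For all $g\ge1$ and $v\in H$, the theory of $Y$ satisfies
$$[\Omega_{g,1}(v)]_{2g-1}=-(t_1+t_2)\,(v,e_1)\,\lambda_g\lambda_{g-1}.\tag{11}$$
The theory of $[V/G]$ satisfies (11) for $v=e_1$, and for all $v$ if $G$ is cyclic.

*Proof.* Constant maps to $Y$ contribute $\int_Yv\,e(\mathbb E^\vee\otimes T_Y)$. Its component of degree $2g-1$ is $-\lambda_g\lambda_{g-1}\int_Yv\,c_1^T(Y)$, and $c_1^T(Y)=t_1+t_2$.

For $\beta\ne0$, the space $\overline M_{g,1}(Y,\beta)$ is proper, of virtual dimension $g$. Its contribution is therefore polynomial in the $t_i$. The total degree is $2g-2$ for $v=1$, and $2g-1$ for $v=E_j$. So only the nonequivariant virtual class can contribute to (11). That class vanishes, because $Y$ is holomorphic symplectic (see [Ma]).

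For $[V/G]$ and $v=e_1$, the trivial $G$-covers contribute the right side of (11), as above. For a nontrivial cover, the flat bundle associated with $V$ has no sections, since $G$ acts freely on $V\setminus0$. Its $H^1$ therefore has rank $2g-2$. The Euler class of this bundle contributes nothing in degree $2g-1$.

If $G$ is abelian, there are no covers with exactly one marked point and nontrivial monodromy around it. So both sides of (11) vanish for twisted $v$. ∎

**Lemma 7.** Let $\omega$ be semisimple and let $b\in H$. Let $R,R'$ be symplectic, with $R'\equiv R\exp(z^{2g-1}b\star)$ modulo $z^{2g}$. Then
$$[(R'.\omega-R.\omega)_{g,1}(v)]_{2g-1}=c_g\,\omega_{g,1}(b\star v)\,\lambda_g\lambda_{g-1},\qquad c_g\in\mathbb Q^\times.$$
These classes, as $v$ varies, determine $b$.

*Proof.* The degree-$m$ part of $R.\omega$ depends only on $R$ modulo $z^{m+1}$. So we may assume that $R'=R\exp(z^{2g-1}b\star)$.

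Write $b=\sum b_j\pi_j$ in terms of the idempotents $\pi_j$. By Mumford's formula, $\exp(z^{2g-1}b\star)$ multiplies the $j$-th rank-one summand of $\omega$ by
$$\exp\Big(\frac{(2g)!}{B_{2g}}\,b_j\operatorname{ch}_{2g-1}\mathbb E\Big).$$
Acting afterwards by $R$ changes the resulting difference only in degrees above $2g-1$.

In genus $g$, the class $\operatorname{ch}_{2g-1}\mathbb E$ is a nonzero multiple of $\lambda_g\lambda_{g-1}$, and $\lambda_g\lambda_{g-1}\ne0$ [FP]. Finally, $\omega_{g,1}(\pi_j)=(\pi_j,\pi_j)^{1-g}\ne0$. ∎

### 5.2 Rationality

The quantum product of $Y$ is semisimple at $q^\circ$. If $-1\in G$ and the torus is scalar, this is Proposition 5. If $G$ is cyclic, it follows from §2.1, since for $t_1t_2\neq0$ the Chen–Ruan ring becomes the group algebra after rescaling the $e_h$.

So the product is generically semisimple. Teleman's theorem gives $\Omega^Y=R.\omega$ over an algebraic closure $\mathbb K$ of $\operatorname{Frac}\mathbb C[[q]]$.

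**Proposition 8.** The coefficients $R_m$ are rational in $q$, and are regular at every semisimple point off the walls. For the scalar torus, $R$ is $W$-equivariant.

*Proof.* Let $\mathbb F\subset\mathbb K$ be the algebraic closure of $\mathbb C(q)$. The $\psi_j$ and $\theta_j$ are defined over $\mathbb F$. The series $R$ has three properties: it is symplectic, its columns satisfy (3), and $R.\omega$ satisfies (11). We show by induction on $m$ that these properties determine $R_m$, and that $R_m$ is defined over $\mathbb F$.

Equation (5) gives
$$(\theta_k-\theta_j)\,(R_m\psi_j,\psi_k)=\big(d(R_{m-1}\psi_j),\psi_k\big).$$
This determines the off-diagonal entries of $R_m$, over $\mathbb F$. If $m$ is even, the symplectic condition determines the diagonal entries from the lower coefficients.

Suppose $m=2g-1$. Truncate $\log R$ after $z^m$, erase the diagonal entries of its $z^m$ coefficient, and exponentiate. The result $R'$ is symplectic and depends only on data already determined. Moreover $R\equiv R'\exp(z^mb\star)$ modulo $z^{m+1}$ for some $b$. Lemma 7 and (11) determine $b$, over $\mathbb F$. This completes the induction.

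The three properties are preserved by $\operatorname{Gal}(\mathbb F/\mathbb C(q))$, and in the scalar case by $W$. Uniqueness therefore gives rationality and equivariance.

At a semisimple point off the walls, a general $v\in\mathfrak h$ acts with simple eigenvalues. Lemma 2 gives holomorphic solutions with leading terms $\psi_j$. By Lemma 1, each $R\psi_j$ is a $\mathbb C[[z]]$-multiple of one of them, so it is holomorphic. ∎

Thus $\Omega^Y$ is rational and regular at $q^\circ$, with value $R(q^\circ).\omega(q^\circ)$.

### 5.3 The value at $q^\circ$

Let $R^{\rm orb}$ be the $R$-matrix of $[V/G]$.

**The cyclic case.** By §2.1, the two theories have the same equation (3) in the formal neighbourhood of $q^\circ$. Lemma 1 and the symplectic condition give
$$R(q^\circ)=R^{\rm orb}\exp\sum_{g\ge1}z^{2g-1}b_g\star\qquad\text{for some }b_g\in H.$$
Both theories satisfy (11) for all $v$. By Lemma 7 and induction on $g$, every $b_g$ vanishes.

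**The case $-1\in G$, with the scalar torus.** By Proposition 5, the normalized idempotents at $q^\circ$ are the $\chi_j$. A semisimple Frobenius algebra is determined by its pairing, its unit and its idempotent lines. So $\omega(q^\circ)$ is the degree-zero part of the orbifold theory.

Near a good point of the wall of $\beta$, the semisimple locus is connected, and $s_0^\beta$ is a normalized idempotent on it. Lemma 1 gives
$$R\,s_0^\beta=D(z)\,s^\beta,\qquad D\in1+z\mathbb C[[z]].$$
By (6), the series $D$ is locally constant as the good point moves along the wall. The good points form a nonempty Zariski open subset of an irreducible divisor, so $D$ depends only on the wall. Since $R$ is $W$-equivariant and $W$ is transitive on roots, $D$ is the same for all walls.

Proposition 5 now gives, for every $j$,
$$R(q(y))\,O\chi_j=D(z)\,O\,(A+\nu B)\chi_j.\tag{12}$$
This holds first near $y=-\epsilon_j$, and then for all $|y|<1$ by analytic continuation of each coefficient. At $y=0$, formula (10) and §2.3 yield
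$$R(q^\circ)=\frac{D(z)}{\Delta_{1/4}(z)}\,R^{\rm orb}.$$

The scalar factor is symplectic, so it equals $\exp\sum b_gz^{2g-1}$ with $b_g\in\mathbb C$. Suppose $g$ is least with $b_g\ne0$. Both theories satisfy (11) for $v=e_1$, so Lemma 7 forces $b_g\,\omega_{g,1}(e_1)=0$. But
$$\omega_{g,1}(e_1)=\sum_j(|G|/d_j)^{2g-2}>0.$$
This is a contradiction. Hence $R(q^\circ)=R^{\rm orb}$, and Theorem A is proved. ∎

## 6. Proof of Theorem B

Write $\Omega^{Z/X}=\Omega^Z_c+\Omega^Z_+$, separating constant from nonconstant maps.

A degree-zero twisted stable map to $\mathcal X$ is constant on coarse spaces, and the order of its monodromy group is locally constant in moduli. Write the degree-zero theory as $\Omega_c^{\mathcal X}+\Omega_+^{\mathcal X}$, separating trivial from nontrivial monodromy. Since $G$ acts freely on $V\setminus0$, maps of the second kind factor through the gerbe $\mathcal S\subset\mathcal X$ over $S$. We use the same notation for $Y$ and $[V/G]$.

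We will show that the three quantities
$$\Omega_+^Z,\qquad\Omega_+^{\mathcal X},\qquad\Omega_c^Z-\Omega_c^{\mathcal X}\tag{13}$$
are obtained from their equivariant counterparts by one and the same linear operation. The argument expresses each as a sum over the components of $S$, so we write it for connected $S$.

**Step 1: degeneration to the normal bundle.** Let $\mathcal N$ be the normal bundle of $\mathcal S$, and let $\tilde N$ be the crepant resolution of its coarse space. Let $\mathcal W$ be the blow-up of $\mathcal X\times\mathbb A^1$ along $\mathcal S\times0$. Its special fibre is
$$\operatorname{Bl}_{\mathcal S}\mathcal X\ \cup\ \mathbb P(\mathcal N\oplus\mathcal O).$$

Along the strict transform of $\mathcal S\times\mathbb A^1$, the stack $\mathcal W$ is locally $\mathbb C^k\times[V/G]\times\mathbb A^1$. Replace it there by the crepant resolution. This gives a proper family $\widetilde{\mathcal W}\to\mathbb A^1$ with general fibre $Z$. The classes $\gamma_i$ and $M\gamma_i$ extend over the two families, by the formulas that define them.

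The nonconstant stable maps contracted by the resolution have moduli proper over $\mathbb A^1$. The same holds for the degree-zero maps with nontrivial monodromy into the strict transform of $\mathcal S\times\mathbb A^1$. Both families of targets are smooth over $\mathbb A^1$ near the images of these maps. By deformation invariance, $\Omega_+^Z$ and $\Omega_+^{\mathcal X}$ can be computed on $\tilde N$ and $\mathcal N$.

For the constant maps,
$$\Omega^Z_c=\int_Z\gamma_1\cdots\gamma_n\,e(\mathbb E^\vee\otimes T_Z).$$
The same formula holds on $\mathcal X$, with the untwisted parts of the insertions. Specialize both integrals to the special fibre, using the relative logarithmic tangent bundles. The contributions of $\operatorname{Bl}_{\mathcal S}\mathcal X$ cancel in the difference. What remains is the difference of the integrals over $\mathbb P(\mathcal N\oplus\mathcal O)$ and over its resolution along the zero section, with tangent bundles logarithmic at infinity.

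**Step 2: integration along the fibres.** All these spaces are fibre bundles over $S$. For maps into the fibres, the virtual class is $e(\mathbb E^\vee\otimes T_S)$ times the virtual class relative to $S$. The Euler classes in Step 1 factor in the same way. So each quantity in (13) equals
$$\int_Se(\mathbb E^\vee\otimes T_S)\,\Xi,\qquad\Xi\in H^*(S\times\overline M_{g,n}),$$
where $\Xi$ is the corresponding fibrewise push-forward. The formation of $\Xi$ commutes with base change.

Let $K$ be the normalizer of $G$ in $GL(V)$. The frames of $\mathcal N$ that identify the stabilizer with $G$ form a principal $K$-bundle $P\to\mathcal S$. The group $K$ is reductive, with maximal torus $T$. Hence $H^*(S)\to H_T^*(P)$ is injective.

After pull-back to $P$, the bundles $\mathcal N$ and $\tilde N$ become $P\times[V/G]$ and $P\times Y$, equivariantly for $T$. Their compactifications become products in the same way. Each $\gamma_i$ becomes an $H_T^*(P)$-linear combination of $1,E_1,\dots,E_\ell$, and $M\gamma_i$ becomes the same combination of their images under $M$.

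Therefore the first two classes $\Xi$ pull back to $\Omega_+^Y$ and $\Omega_+^{[V/G]}$, extended multilinearly over $H_T^*(P)$. These are polynomial in the $t_i$, because the moduli spaces are proper.

The third pulls back to a difference of equivariant integrals over $[\mathbb P^2/G]$ and its resolution at the origin. This is again polynomial. In the localization formula the contributions at infinity cancel, leaving $\Omega_c^Y-\Omega_c^{[V/G]}$.

**Step 3: conclusion.** By Theorem A, the coefficients of $\Omega^Y_+$ are rational in $q$ and regular at $q^\circ$, and
$$\Omega_+^Y(q^\circ)+\big(\Omega_c^Y-\Omega_c^{[V/G]}\big)=\Omega_+^{[V/G]}.$$
Passing to $Z$ identifies the variables within each monodromy orbit. The resulting subtorus contains $q^\circ$, so rationality and regularity are preserved. By Steps 1 and 2, the same identity holds for the quantities (13). This proves the first assertion of Theorem B.

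The case $(g,n)=(0,3)$ with $\gamma_3=1$ shows that $M$ is an isometry. With $\gamma_3$ arbitrary, it shows that $M$ is a ring isomorphism. ∎

## 7. Proof of Theorem C

We use the scalar torus on $V$ and the notation of §4. Put $p=q(1)$ and
$$Q^+=\{q_j=1\text{ for all }j\text{ with }\epsilon_j=-1\},\qquad H^+=\{\phi_j:\epsilon_j=-1\}^\perp.$$
Then $p\in Q^+$ and $H^+=\mathbb Ce_1\oplus\operatorname{Lie}Q^+$.

**The restricted product.** For $v\in H^+$, formula (2) shows that $v\star$ is holomorphic near $p$. Along $Q^+$ it commutes with the residues of the walls through $p$, so it preserves $H^+$. This gives a family of Frobenius algebras on $H^+$, parametrized by a neighbourhood of $p$ in $Q^+$. Its structure constants are given by (2), omitting the roots with $\beta_+=0$.

For $\epsilon_j=1$, put $\psi_j=O(\pi/2)\chi_j=\sqrt2\cos(\pi a)\chi_j$. By (8), these vectors form an orthonormal basis of $H^+$. By continuity along the segment, they are common eigenvectors of the operators $v\star$ at $p$, for $v\in H^+$. So $H^+$ is semisimple at $p$.

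**Its solutions.** A general $v\in\operatorname{Lie}Q^+$ has distinct eigenvalues on the $\psi_j$. Add to $v$ a general combination of the fields $\eta_k\partial_{\eta_k}$ belonging to the walls through $p$. This moves the eigenvalues on the $\phi_k$ with $\epsilon_k=-1$, and makes the eigenvalues on the $\psi_j$ simple in all of $H$.

Lemma 2 now gives solutions $\hat s^j$ near $p$ with $\hat s_0^j(p)=\psi_j$. Their residues are zero. So along $Q^+$ they take values in $H^+$, and they solve (3) for the restricted product.

On the segment, $\hat s^j_0=O\chi_j$. By Lemma 1 and (12), we can rescale $\hat s^j$ by a series in $z$ so that it equals $O(A+\nu B)\chi_j$ there. Letting $y\to1$ and using (10) gives
$$\hat s^j(p)=\frac{\Delta_{2a}(z/2)}{\Delta_{1/2}(z/2)}\,\psi_j.\tag{14}$$

**Comparison with the orbifold.** The invariants in Theorem C have degree zero in the weight of the torus, so we may take that weight to be $2$. View class functions on $\bar G$ as even functions on $G$, and put
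$$\kappa(f)=\cos(\pi a)f\in H^+.$$
The map $\kappa$ preserves the unit and sends $\chi_j$ to $\psi_j/\sqrt2$. By §2.3, it is an algebra isomorphism from the Chen–Ruan ring of $[\mathbb C^3/\bar G]$ to $H^+$ at $p$. The orbifold pairing is
$$\tfrac18(f,f')=\tfrac14(\kappa f,\kappa f').$$
By §2.3 and (14), $\kappa$ sends the columns of the orbifold $R$-matrix to the vectors $\hat s^j(p)$, up to invertible scalar series. We absorb these series into the solutions.

These initial values determine the entire germ of the product. Indeed, a semisimple algebra is determined by its unit and its idempotent lines, so $\Theta$ and the $\theta_j$ are fixed rational functions of the leading terms $\hat s^k_0$. Equation (5) then expresses the first derivatives of every $\hat s^j_m$ in terms of the coefficients $\hat s^k_{m'}$ themselves. By induction, all higher derivatives at $p$ are determined by the values at $p$. Hence $\kappa$ identifies the two big quantum products.

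Under the identification of §2.3 with $t=2$, a twisted class $x$ corresponds to the class function $2x$. We have
$$(\kappa(2x),\phi_\beta)=(x,\,2\sin(2\pi a)\beta_+)=l_\beta(x),\qquad\tau(\beta)\big|_{y=1}=\frac{\beta_+(1)}{|\bar G|}.$$
Substituting these in (2), and including the factor $\frac14$ from the pairings, gives Theorem C. ∎

## References

[BCR] A. Brini, R. Cavalieri, D. Ross, *Crepant resolutions and open strings*, J. reine angew. Math. 755 (2019).

[BG1] J. Bryan, A. Gholampour, *Root systems and the quantum cohomology of ADE resolutions*, Algebra Number Theory 2 (2008); arXiv:0707.1337.

[BG2] J. Bryan, A. Gholampour, *Hurwitz–Hodge integrals, the $E_6$ and $D_4$ root systems, and the crepant resolution conjecture*, arXiv:0708.4244.

[BG3] J. Bryan, A. Gholampour, *The quantum McKay correspondence for polyhedral singularities*, Invent. Math. 178 (2009); arXiv:0803.3766.

[BGr] J. Bryan, T. Graber, *The crepant resolution conjecture*, arXiv:math/0610129.

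[BM] A. Brini, J. Ma, *Integral and higher-genus quantum McKay correspondence in type D*, arXiv:2610.22359.

[CCIT] T. Coates, A. Corti, H. Iritani, H.-H. Tseng, *Computing genus-zero twisted Gromov–Witten invariants*, Duke Math. J. 147 (2009); see also arXiv:0704.2034, Theorem 1.

[DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 15.

[DR] V. Dlab, C. M. Ringel, *Indecomposable representations of graphs and algebras*, Mem. Amer. Math. Soc. 173 (1976).

[FP] C. Faber, R. Pandharipande, *Hodge integrals and Gromov–Witten theory*, Invent. Math. 139 (2000).

[Gi] A. Givental, *Semisimple Frobenius structures at higher genus*, Int. Math. Res. Not. (2001).

[Hu1] X. Hu, *The quantum McKay correspondence for singularities of type D*, arXiv:1207.4545.

[Hu2] X. Hu, *On the crepant resolution conjecture for Gromov–Witten gravitational ancestors in all genera for surface singularities*, arXiv:1308.0997.

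[Ko] B. Kostant, *The McKay correspondence, the Coxeter element and representation theory*, Astérisque, hors série (1985).

[LP] Q. Li, F. Perroni, *Equivariant cohomological crepant resolution conjecture for ADE-orbifolds*, arXiv:2609.17494.

[Ma] D. Maulik, *Gromov–Witten theory of $A_n$-resolutions*, Geom. Topol. 13 (2009).

[P1] F. Perroni, *Orbifold cohomology of ADE-singularities*, thesis, SISSA, 2005; arXiv:math/0510528.

[P2] F. Perroni, *Chen–Ruan cohomology of ADE singularities*, Internat. J. Math. 18 (2007).

[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline M_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).

[PT] R. Pandharipande, H.-H. Tseng, *Higher genus Gromov–Witten theory of $\mathrm{Hilb}^n(\mathbb C^2)$ and CohFTs associated to local curves*, Forum Math. Pi 7 (2019).

[Ru] Y. Ruan, *The cohomology ring of crepant resolutions of orbifolds*, Contemp. Math. 403 (2006).

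[Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).

[Ts] H.-H. Tseng, *Orbifold quantum Riemann–Roch, Lefschetz and Serre*, Geom. Topol. 14 (2010).

[Zh] J. Zhou, *Crepant resolution conjecture in all genera for type A singularities*, arXiv:0811.2023.
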